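# Global nonlinear stability of large cylindrical gravitational waves under translation-invariant perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every cylindrical gravitational wave with smooth compactly supported wave data is globally stable among vacuum spacetimes with one translational Killing field. The amplitude and polarization of the wave are arbitrary. The perturbations need not be rotationally symmetric, and their wave data may decay like an arbitrarily small power of the radius. The perturbed spacetimes are causally geodesically complete and disperse.

## 1. Introduction

### The problem

Give $\mathbb R^2$ the metric of constant negative curvature $h=2(d\phi^1)^2+\frac12e^{-4\phi^1}(d\phi^2)^2$. The Einstein vacuum equations with a spacelike translational Killing field $\partial_z$ reduce [M] to the following system in $2+1$ dimensions:
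$$\operatorname{Ric}(g)=\phi^*h,\qquad \operatorname{tr}_g\nabla d\phi=0. \tag{1.1}$$
The vacuum metric is
$$\mathbf g=e^{-2\phi^1}g+e^{2\phi^1}(dz+\mathcal A)^2,\qquad d\mathcal A=e^{-4\phi^1}*d\phi^2. \tag{1.2}$$
Initial data $(q,K,\phi_0,\phi_1)$ on $\Sigma=\mathbb R^2$ consist of the induced metric, the second fundamental form $K=\nabla n$, the map, and its normal derivative. They are always assumed to be smooth and to satisfy the constraints
$$R_q+(\operatorname{tr}K)^2-|K|^2=|\phi_1|^2+|d\phi_0|^2,\qquad \operatorname{div}K-d\operatorname{tr}K=h(\phi_1,d\phi_0).$$

The classical large solutions are obtained as follows. Take smooth, radial, compactly supported wave map data of any size. By Christodoulou and Tahvildar-Zadeh [CT1], they generate a global smooth wave map $\bar\phi$ on Minkowski space $\mathbb R^{1+2}$. Choose $R\ge1$ so that $\bar\phi=0$ for $r\ge R+|t|$, and put
$$u=t-r+R+2,\qquad v=t+r+R+2 .$$
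Then $\bar\phi$ solves (1.1) together with the metric (see [BCM])
$$\bar g=e^{2k}(-dt^2+dr^2)+\alpha^2r^2d\theta^2,\qquad \partial_vk=r|\partial_v\bar\phi|_h^2,\quad \partial_uk=-r|\partial_u\bar\phi|_h^2. \tag{1.3}$$
Here $k=0$ for $r\ge R+|t|$, and $\alpha\in(0,1]$ is the constant value of $e^k$ on the axis. We call $(\bar g,\bar\phi)$ a *cylindrical wave*. Those with $\bar\phi^2=0$ are Einstein–Rosen waves. The deficit angle $2\pi(1-\alpha)$ can be arbitrarily close to $2\pi$.

### Previous results

It is conjectured that all asymptotically flat data for (1.1) have geodesically complete developments [AGS]. The best results I know are these.

- **Large data with rotational symmetry.** Berger, Chruściel and Moncrief [BCM] treat cylindrical symmetry. Andersson, Gudapati and Szeftel [AGS] treat equivariant maps.
- **Small data without rotational symmetry.** Huneau [H2] proves global stability of Minkowski space when the data for $\phi$ are small and compactly supported. Without compact support, she obtains existence for an exponentially long time [H1].

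The stability theorems of Choquet-Bruhat and Moncrief [CM], for compact surfaces, and of Luk and Oh [LO], for data asymptotically flat in three space dimensions, concern different classes of spacetimes.

### The new result

Using Cartesian components, set $|F|_{m,p}=\sum_{j\le m}\sup(1+r)^{p+j}|\partial^jF|$.

**Theorem 1.** *Let $(\bar g,\bar\phi)$ be any cylindrical wave, and let $\delta>0$. Suppose that the data $(q,K,\phi_0,\phi_1)$ are such that*
$$\varepsilon:=|q-\bar q|_{10,0}+|K-\bar K|_{9,1}+|\phi_0-\bar\phi_0|_{10,\delta}+|\phi_1-\bar\phi_1|_{9,1+\delta}$$
*is sufficiently small, depending on the wave and on $\delta$.*

**(a)** *The maximal globally hyperbolic development $(g,\phi)$ is future and past causally geodesically complete. The vacuum spacetime (1.2) is globally hyperbolic and causally geodesically complete.*

**(b)** *The future of $\Sigma$ is the union of three regions:*

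1. *a fixed compact region, on which $(g,\phi)\to(\bar g,\bar\phi)$ in $C^5$ as $\varepsilon\to0$;*
2. *an exterior region, in which the solution is $O(\varepsilon)$-close to the background in the sense of Proposition 4;*
3. *a region $[\tau_0,\infty)\times\mathbb R^2$, in which $g=-d\tau^2+\tau^2\gamma_\tau$. The metrics $\gamma_\tau$ converge uniformly to a complete metric of curvature $-1$. For some $c'>0$, with norms taken with respect to $d\tau^2+\tau^2\gamma_\tau$,*
$$|\phi|+\tau|d\phi|+\tau^2|\operatorname{Riem}(g)|\lesssim\tau^{-c'}.$$

*The same description holds in the past.*

Thus the causal completeness conjecture holds on open sets of large data with no rotational symmetry. The theorem is new even for $\bar\phi=0$, where it removes the compact support hypothesis from the global existence result of [H2]. Our decay rates are not sharp, and they are weaker than those of [H2] for her data. We do not prove the conjecture for all large data.

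**Examples.** Every cylindrical wave has many nonsymmetric perturbations of this kind. Keep its data in $r\le R$. In $r\ge R$ take $K=0$, $\phi_1=0$, $q=dr^2+J^2d\theta^2$, and any $\phi_0$ supported in $r>R$ with $|\phi_0|_{12,\delta}$ small. The constraints hold if
$$J=\alpha r-\frac12\int_R^r(r-r')\big(J|\partial_r\phi_0|_h^2+J^{-1}|\partial_\theta\phi_0|_h^2\big)(r',\theta)\,dr'.$$
The last bracket is $O(|\phi_0|_{12,\delta}^2\,r'^{-1-2\delta})$. A contraction argument therefore gives a solution with $J/r-\alpha$ small, together with ten derivatives in $r\partial_r$ and $\partial_\theta$.

### Method

The strategy comes from Krieger's stability theorem for large radial wave maps on Minkowski space [Kr]. There, the pointwise decay estimates of [CT2] make the large symmetric solution perturbative after a long time, and local theory handles the interval before that time.

With gravity, the metric (1.3) does not decay: $k$ changes by a large amount across the outgoing wave at all times. We show that it nevertheless has late hyperboloidal slices whose data are close to the Minkowskian ones in a scale-invariant norm (§5). We then prove stability to the future of such slices (§4) and in the exterior (§3).

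We also borrow the following tools:

- the frame reduction of the Einstein equations, from Friedrich [F];
- the null geodesic gauge of Newman and Unti, recently used in [LOW];
- energy estimates of Fuchsian type, as in [BOO];
- Gaussian coordinates near the open Milne spacetime, as in Wang and Yuan [WY];
- the use of the hyperbolic Hardy inequality for two-dimensional wave maps, as in Wong [W].

## 2. Preliminaries

### Local theory

On a surface, the $H^m_{ul}$ norm is the supremum of the $H^m$ norms over unit balls. For $m\ge3$ this space is an algebra and embeds in $C^{m-2}$. If a weight $w$ varies by a bounded factor on unit balls, summing local estimates gives
$$\|FG\|_{H^m(w)}+\sum_{j\le m}\|[\partial^j,F]\partial G\|_{L^2(w)}\lesssim\|F\|_{H^m_{ul}}\|G\|_{H^m(w)}. \tag{2.1}$$

We use the standard theory of quasilinear symmetric hyperbolic systems in $H^m_{ul}$, $m\ge3$ [Ka]. Smooth data have a unique smooth local solution. It continues as long as this norm stays bounded and the coefficient of the time derivative stays uniformly positive. On a bounded time interval, a small perturbation of a solution with bounded derivatives grows by at most a constant factor. By finite propagation speed, these statements also hold on surfaces of bounded geometry.

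The weighted energy identities below are justified by first multiplying the weight by $\chi(\rho+Cs-n)$ and then letting $n\to\infty$. Here $s$ is time, $\rho$ is a smoothed distance function, and $\chi(a)$ is a positive nonincreasing function equal to $1$ for $a\le0$ and to $e^{-3a}$ for large $a$. If $C$ exceeds the propagation speed, the extra term has a favorable sign.

### A first-order reduction

In three dimensions the Ricci tensor determines the curvature. This allows us to recover the geometry from ordinary differential equations without losing derivatives.

Take as unknowns a Lorentzian metric $g$, a metric connection $\nabla$ with torsion $\mathcal T$, a map $\phi$, and an $\mathbb R^2$-valued one-form $\psi$. Let $\Gamma$ denote the Christoffel symbols of $h$. Let $\Omega$ be the algebraic curvature tensor with Ricci contraction $h(\psi_a,\psi_b)$. Put
$$H_{ab}=(\nabla_a\psi)_b+\Gamma(\phi)(\psi_a,\psi_b),\qquad \mathcal W_{ab}=H_{ab}-H_{ba},$$
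$$\mathcal Z=\operatorname{Curv}(\nabla)-\Omega,\qquad \mathcal C=d\phi-\psi .$$
For a future causal vector field $X$ and a future timelike vector field $Y$, the *reduced equations* are
$$i_X\mathcal T=0,\quad i_X\mathcal Z=0,\quad i_Y\mathcal C=0,\quad i_Y\mathcal W=0,\quad g^{ab}H_{ab}=0. \tag{2.2}$$
Initial data determine $\psi$, and the connection in tangential directions, along the initial surface.

**Lemma 2.** *A solution of (2.2) arising from initial data solves (1.1), with $\psi=d\phi$, in the domain of dependence of the initial surface.*

*Proof.* The pullbacks of $\mathcal T,\mathcal C,\mathcal W$ to the initial surface vanish by construction. The pullback of $\mathcal Z$ vanishes by the constraints and the Gauss–Codazzi equations. Since $X$ and $Y$ are transversal, all four forms vanish there.

Work with components in a local frame. Write $\equiv$ for equality modulo terms linear in $(\mathcal T,\mathcal Z,\mathcal C,\mathcal W)$ with smooth coefficients. The first Bianchi identity and the symmetries of $\Omega$ give $d\mathcal T\equiv0$. Since $\Gamma$ is symmetric, $\mathcal W=d\psi-\psi(\mathcal T)$. Hence $d\mathcal C\equiv0$ and $d\mathcal W\equiv0$.

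The second Bianchi identity gives $d\mathcal Z\equiv-d^\nabla\Omega$. In three dimensions, and modulo torsion, the components of $d^\nabla\Omega$ are linear combinations of those of
$$\nabla^a\big(h(\psi_a,\psi_b)-\tfrac12g_{ab}h(\psi^c,\psi_c)\big)\equiv h(H^a{}_a,\psi_b)+h(\psi^a,\mathcal W_{ab})\equiv0 .$$

Cartan's formula and (2.2) now show that $\mathcal L_X\mathcal T$, $\mathcal L_X\mathcal Z$, $\mathcal L_Y\mathcal C$ and $\mathcal L_Y\mathcal W$ are all $\equiv0$. This is a homogeneous linear transport system with causal characteristics and zero data, so its solution vanishes. ∎

**Lemma 3.** *Given $T<\infty$, for small $\varepsilon$ the data of Theorem 1 have a development on $[0,T]\times\mathbb R^2$ that is uniformly $O(\varepsilon)$-close to $(\bar g,\bar\phi)$ in $C^7$.*

*Proof.* Obtain a background orthonormal frame from the Cartesian frame by the Gram–Schmidt process. Require the unknown coframe and connection forms to take their background values on $\partial_t$, and let $X=Y=\partial_t$.

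The first two equations in (2.2) are then ordinary differential equations for the remaining components. In the unknown orthonormal frame, the other equations read
$$e_0\psi_0=\textstyle\sum_ie_i\psi_i+\cdots,\qquad e_0\psi_i=e_i\psi_0+\cdots,\qquad e_0\phi=\psi_0,$$
where the dots contain no derivatives. This system is symmetric hyperbolic. Apply the local theory in $H^9_{ul}$, and then Lemma 2. ∎

### Trajectories

A *trajectory* is a causal curve $\xi$ for $g$ that satisfies, for some constants $p$ and $m$,
$$\nabla_{\dot\xi}\dot\xi=\pm p\,(i_{\dot\xi}d\mathcal A)^\sharp-\tfrac12\operatorname{grad}\big(m^2e^{-2\phi^1}+p^2e^{-4\phi^1}\big). \tag{2.3}$$
Causal geodesics of $g$ are trajectories with $p=m=0$.

A causal geodesic of $\mathbf g$ with mass $m$ and $z$-momentum $p$ projects to a trajectory. To see this, multiply its Hamiltonian $\frac12(\mathbf g^{-1}+m^2)$ by $e^{-2\phi^1}$, which only reparametrizes the flow on the zero level set. The two parameters are comparable when $\phi$ is bounded.

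## 3. The exterior region

We may assume $\delta\le\frac12$. Put $\kappa=\delta/2$.

### Coordinates and frame

Along the circle $r=r_0\ge R$ in $\Sigma$, let $n'$ be the outward unit normal and $e$ the unit tangent. Put
$$L=|dr|_q(n+n'),\qquad N=\frac{n-n'}{2|dr|_q}.$$
Follow the null geodesics with initial velocity $L$, using the affine parameter $\lambda$ that starts at $r_0$. Keep $r_0$ and $\theta$ constant along them, and transport $L,N,e$ in parallel. Define one-forms $\beta,\mu,\nu$, which vanish on $L$, by
$$\nabla L=\beta L+\mu e,\qquad \nabla N=-\beta N+\nu e,\qquad \nabla e=\nu L+\mu N .$$
For $X\in\{N,e\}$ and $\omega\in\{\beta,\mu,\nu\}$, the equations $i_L\mathcal T=0$ and $i_L\mathcal Z=0$ say that
$$[L,X]=-\beta(X)L-\mu(X)e,\qquad L(\omega(X))=-\mu(X)\omega(e)+\Omega_\omega(L,X). \tag{3.1}$$
Here $\Omega_\omega$ is the corresponding component of $\Omega$. The first equation propagates the initial identities $e(r_0)=0$ and $N(r_0)=-1$.

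Set
$$x=\log r_0,\qquad \eta=\log(\lambda/r_0),\qquad \ell=\sqrt{\lambda r_0}.$$
Our domain is $\eta\ge0$, $x\ge\log R$, $\theta\in S^1$. Introduce the frame
$$E_1=\lambda L=\partial_\eta,\qquad E_2=r_0N=-\partial_x+(1+a_2)\partial_\eta+b_2\partial_\theta,\qquad E_3=\ell e=a_3\partial_\eta+b_3\partial_\theta .$$
Its nonzero inner products are $-g(E_1,E_2)=g(E_3,E_3)=\ell^2$. We have $a_i=E_i\log\lambda$, where $a_1=1$. Also put
$$x_i=E_ix,\qquad \beta_i=\beta(E_i),\qquad \mu_i=\frac\lambda\ell\mu(E_i),\qquad \nu_i=\frac{r_0}\ell\nu(E_i),\qquad \Psi_i=\psi(E_i).$$
Then
$$\begin{aligned}
\nabla_{E_i}E_1&=(a_i+\beta_i)E_1+\mu_iE_3,\\
\nabla_{E_i}E_2&=(x_i-\beta_i)E_2+\nu_iE_3,\\
\nabla_{E_i}E_3&=\tfrac12(a_i+x_i)E_3+\nu_iE_1+\mu_iE_2 .
\end{aligned} \tag{3.2}$$

### The equations

Let $Q$ denote any linear combination of the $h(\Psi_i,\Psi_j)$ with constant coefficients. Each $\ell^{-2}\Omega(E_i,E_j,E_k,E_l)$ has this form. Writing $'=\partial_\eta$, equations (3.1) become
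$$\begin{aligned}
\mu_3'&=\mu_3-\mu_3^2+Q,&\qquad \mu_2'&=(\tfrac12-\mu_3)\mu_2+Q,\\
\beta_3'&=(\tfrac12-\mu_3)\beta_3+Q,& \beta_2'&=-\mu_2\beta_3+Q,\\
\nu_3'&=-\mu_3\nu_3+Q,& \nu_2'&=-\tfrac12\nu_2-\mu_2\nu_3+Q,\\
a_3'&=-(\tfrac12+\mu_3)a_3-\beta_3,& a_2'&=-a_2-\beta_2-\mu_2a_3,\\
b_3'&=(\tfrac12-\mu_3)b_3,& b_2'&=-\mu_2b_3 .
\end{aligned} \tag{3.3}$$
Let $G$ be the list of these ten unknowns. The background is flat in this region, with $\lambda=r$ and $r_0=r-t$. Its list $\bar G$ has
$$\mu_3=1,\qquad a_2=\nu_3=-\tfrac12e^{-\eta},\qquad b_3=\alpha^{-1}e^{-\eta/2},$$
and all other entries zero.

Take $Y=\kappa E_1+E_2$. The remaining reduced equations are
$$2H_{21}=H_{33},\qquad 2H_{12}=H_{33},\qquad \kappa\mathcal W_{13}+\mathcal W_{23}=0,\qquad Y\phi=\psi(Y).$$
By (3.2), they read
$$\begin{aligned}
2\kappa E_2\Psi_1-\kappa E_3\Psi_3+\kappa\Psi_2&=\mathcal R,\\
2E_1\Psi_2-E_3\Psi_3+\Psi_2&=\mathcal R,\\
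Y\Psi_3-\kappa E_3\Psi_1-E_3\Psi_2+\tfrac12(1+\kappa)\Psi_3&=\mathcal R,\\
\kappa_1(Y\phi-\kappa\Psi_1-\Psi_2)&=0 .
\end{aligned} \tag{3.4}$$
The constant $\kappa_1>0$ is chosen below. Each $\mathcal R$ is a linear combination of terms $\Gamma(\phi)(\Psi_i,\Psi_j)$ and of products of some $\Psi_j$ with one of $\mu_3-1,\mu_2,\beta_i,\nu_i,a_i$, where $i=2,3$. Write $V=(\Psi_1,\Psi_2,\Psi_3,\phi)$.

**Proposition 4.** *There is $c\in(0,\frac14]$ such that, for small $\varepsilon$, the system (3.3)–(3.4) has a solution for all $\eta\ge0$ and $x\ge\log R$. It defines a solution of (1.1). For derivatives in $(\eta,x,\theta)$ of order $j\le5$,*
$$|\partial^j(G-\bar G)|\lesssim\varepsilon,\qquad |\partial^j(\mu_3-1)|+e^{\kappa x}|\partial^jV|\lesssim\varepsilon e^{-c\eta}. \tag{3.5}$$
*Along future causal curves,*
$$\dot x\le0,\qquad |\dot x|+|\dot\theta|\lesssim\dot\eta. \tag{3.6}$$
*No trajectory in this region reaches $\eta=\infty$ in finite parameter.*

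*Proof.* At $\eta=0$, the list $G$ is a smooth function of $\theta$, $q$, $r\partial q$ and $rK$. Hence initially, with respect to the measure $dx\,d\theta$,
$$\|G-\bar G\|_{H^7_{ul}}+\|e^{\kappa x}V\|_{H^7}\lesssim\varepsilon .$$
We make the bootstrap assumption $\|G-\bar G\|_{H^7_{ul}}+\|V\|_{H^7_{ul}}\le\varepsilon^{1/2}$.

**Step 1: hyperbolicity.** Write the left side of (3.4) as
$$A^\eta\partial_\eta V+A^x\partial_xV+A^\theta\partial_\theta V+MV.$$
The matrices $A^\eta,A^x,A^\theta$ are symmetric. The matrix $A^\eta$ is uniformly positive, because $a_2\ge-\frac12-C\varepsilon^{1/2}$ and $a_3$ is small. The matrix $A^x$ is constant, with
$$V\cdot A^xV=-2\kappa|\Psi_1|^2-|\Psi_3|^2-\kappa_1|\phi|^2\le0 .$$
So no boundary condition is needed at $x=\log R$. Local solutions are obtained by extending the data across the boundary, and they do not depend on the extension.

**Step 2: decay of $V$.** For $\tilde V=e^{\kappa x}V$, the constant matrix $M$ is replaced by $M-\kappa A^x$. Its quadratic form is
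$$2\kappa^2|\Psi_1|^2+\kappa\Psi_1\!\cdot\!\Psi_2+|\Psi_2|^2+\tfrac{1+3\kappa}2|\Psi_3|^2+\kappa\kappa_1|\phi|^2-\kappa_1\phi\cdot(\kappa\Psi_1+\Psi_2).$$
This is positive definite once $\kappa_1$ is small in terms of $\kappa$.

Put $\zeta=\varepsilon^{1/2}+e^{-\eta/2}$. In $H^7_{ul}$, the matrices $A^\eta$ and $A^\theta$ are within $O(\zeta)$ of constant matrices, and $\partial_\eta A^\eta=O(\zeta)$ by (3.3). The right side of (3.4) is a matrix of size $O(\zeta)$ applied to $V$. Let
$$\mathcal E=\sum_{|j|\le7}\int\partial_{x,\theta}^j\tilde V\cdot A^\eta\partial_{x,\theta}^j\tilde V\,dx\,d\theta .$$
Apply $A^\eta\partial^j_{x,\theta}(A^\eta)^{-1}$ to the equation for $\tilde V$, pair with $\partial_{x,\theta}^j\tilde V$, and integrate. By (2.1), the commutators contribute $O(\zeta\mathcal E)$. The boundary term is nonpositive. Therefore
$$\mathcal E'\le(-4c+C\zeta)\mathcal E$$
for some $c=c(\kappa)\in(0,\frac14]$. Since $e^{-\eta/2}$ is integrable, $\|\tilde V\|_{H^7}\lesssim\varepsilon e^{-c\eta}$.

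**Step 3: the geometry.** We now have $\|Q\|_{H^7_{ul}}\lesssim\varepsilon^2e^{-2c\eta}$. Integrate (3.3) in the algebra $H^7_{ul}$.

First, $(\mu_3-1)'=-\mu_3(\mu_3-1)+Q$ gives $\mu_3-1=O(\varepsilon e^{-c\eta})$. Next take $\mu_2,\beta_3,\nu_3,b_3,a_3,\nu_2$, in this order. The difference of each from its background value obeys an equation with damping at least $\frac12-C\varepsilon$ and source $O(\varepsilon e^{-c\eta})$. Each difference is therefore $O(\varepsilon e^{-c\eta})$.

It follows that $\beta_2'$ and $b_2'$ are $O(\varepsilon e^{-c\eta})$, so $\beta_2$ and $b_2$ are $O(\varepsilon)$. Finally, $a_2-\bar a_2=O(\varepsilon)$.

This improves the bootstrap assumption and proves global existence. Sobolev embedding and the equations give (3.5). The frame is nondegenerate, since $b_3$ stays positive.

**Step 4: causal curves.** A future causal vector $\sum w_iE_i$ has $w_1,w_2\ge0$ and $w_3^2\le2w_1w_2$. With $y=w_1+w_2$, we get $\dot x=-w_2$, $\dot\eta\approx y$ and $|\dot\theta|\lesssim y$. This proves (3.6). In particular, the whole region lies in the domain of dependence of its data, so Lemma 2 applies.

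Along a trajectory, the components of the right side of (2.3) in the frame $E_i$ are $O(1+y)$, because $V$ is bounded and $\ell\ge1$. By (3.2),
$$\dot y=-w_1^2+w_2^2-w_3^2+O\big((\varepsilon+e^{-\eta})y^2\big)+O(1+y).$$
Since $w_2^2-w_1^2=2w_2y-y^2$, for large $\eta$ we obtain
$$\dot y\le2w_2y+C(1+y).$$
The function $w_2=-\dot x$ is integrable, because $x\ge\log R$. So $y$, and hence $\eta$, is bounded on bounded parameter intervals. ∎

## 4. The future of an almost hyperbolic slice

Consider data on a surface $H$ diffeomorphic to $\mathbb R^2$, with induced metric $q_H$ and shape operator $S$. For $\tau_0>0$ put
$$\gamma=\tau_0^{-2}q_H,\qquad B_0=\tau_0S-I,\qquad U_0=(\phi,\ \tau_0n\phi,\ d\phi|_{TH}).$$
Let $D$ and $d(\cdot,\cdot)$ be the connection and the distance of $\gamma$. We call the data *$(\sigma,\vartheta)$-hyperbolic at scale $\tau_0$* if $\gamma$ is complete and, for some $o\in H$,
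$$|D^jB_0|\le\vartheta,\qquad |D^jU_0|\le\vartheta e^{-\sigma d(o,\cdot)}\qquad(j\le4). \tag{4.1}$$
For small $\sigma$, such data need not be square integrable.

**Proposition 5.** *For each $\sigma\in(0,\frac14]$ there is $\vartheta>0$ such that $(\sigma,\vartheta)$-hyperbolic data have a future development*
$$g=-d\tau^2+\tau^2\gamma_\tau\quad\text{on }[\tau_0,\infty)\times H .$$
*The metrics $\gamma_\tau$ are uniformly equivalent to $\gamma$, and they converge in $H^3_{ul}$ to a metric of curvature $-1$. Moreover,*
$$|\phi|+\tau|d\phi|\lesssim\vartheta(\tau/\tau_0)^{-\sigma/4}.$$
*No trajectory reaches $\tau=\infty$ in finite parameter.*

*Proof.* By scaling, assume $\tau_0=1$. Constants may depend on $\sigma$.

By the first constraint, $\gamma$ has curvature $-1+O(\vartheta)$, with four bounded derivatives. So $(H,\gamma)$ is a Cartan–Hadamard surface of bounded geometry. For $d=d(y,\cdot)$, with any $y\in H$, the comparison theorems give
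$$\tanh d\;\Delta d=1+O(\vartheta),\qquad \operatorname{length}\{d=a\}\lesssim e^{(1+C\vartheta)a}. \tag{4.2}$$

**Step 1: the equations.** Use Gaussian coordinates, put $s=\log\tau$, and take $X=Y=e_0=\partial_\tau$ in (2.2). Transport a local orthonormal frame $\hat e_i$ of $(H,\gamma)$ in parallel along $e_0$, obtaining $e_i$. Define $P$ and $B$ by
$$\tau e_i=P_i^j\hat e_j,\qquad \tau\nabla_{e_i}e_0=(I+B)_i^je_j .$$
Let $\varpi$ be the one-form $g(\nabla e_1,e_2)-\gamma(D\hat e_1,\hat e_2)$ on $H$. Put $\Psi_0=\tau\psi(e_0)$, $\Psi_i=\tau\psi(e_i)$ and $\Psi=(\Psi_1,\Psi_2)$. All these objects are time-dependent tensors on the oriented surface $H$.

With $Q$ again denoting quadratic expressions in $(\Psi_0,\Psi)$, the reduced equations are
$$\partial_sB=-B-B^2+Q,\qquad \partial_sP=-BP,\qquad \partial_s\varpi=P^{-1}Q, \tag{4.3}$$
$$\partial_s\Psi_0=-\Psi_0+P_i^jD_j\Psi_i+\mathcal R,\qquad \partial_s\Psi_i=P_i^jD_j\Psi_0+\mathcal R,\qquad \partial_s\phi=\Psi_0. \tag{4.4}$$
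Here $\mathcal R$ is a sum of products of a component of $(B,\varpi,\Psi_0,\Psi)$ with a component of $(\Psi_0,\Psi)$, with coefficients smooth in $\phi$. The system is symmetric hyperbolic. Initially $P=I$ and $\varpi=0$.

Assume that $B,P-I,\varpi,\phi,\Psi_0,\Psi$ have $H^3_{ul}$ norms at most $\vartheta^{1/2}$. Then Lemma 2 applies and gives $P_i^jD_j\phi=\Psi_i$. With $\Pi=\Psi_0+\phi/2$, equations (4.4) become
$$\begin{aligned}
(\partial_s+\tfrac12)\phi&=\Pi,\\
(\partial_s+\tfrac12)\Pi&=P_i^jD_j\Psi_i+\tfrac14\phi+\mathcal R,\\
(\partial_s+\tfrac12)\Psi_i&=P_i^jD_j\Pi+\mathcal R .
\end{aligned} \tag{4.5}$$

**Step 2: the lowest-order energy.** Fix $y\in H$, and set
$$w=(\cosh d)^{-(1-\sigma)},\qquad Z=D\log\cosh d,\qquad W=\tfrac12\operatorname{div}Z-\tfrac14|Z|^2-\tfrac14 .$$
Then $|Z|\le1$ and $Dw=-(1-\sigma)wZ$. By (4.2), $W=\frac34\cosh^{-2}d+O(\vartheta)$.

Let $\mathcal N$ be the $H^3(w)$ norm of $(\phi,\Pi,\Psi)$, and put $\Xi=\Psi+\frac12\phi Z$. Up to errors of size $O(\vartheta^{1/2}\mathcal N)$ in $L^2(w)$,
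$$(\partial_s+\tfrac12)\Pi=\operatorname{div}\Xi-\tfrac12Z\cdot\Xi-W\phi,\qquad (\partial_s+\tfrac12)\Xi=D\Pi+\tfrac12\Pi Z .$$
Let $\sigma_1=\sigma/16$, and take $\vartheta$ so small that $W\ge-\sigma_1^2/2$. The density
$$\mathfrak e=|\Pi|^2+|\Xi|^2+(W+\sigma_1^2)|\phi|^2$$
is comparable to $|\phi|^2+|\Pi|^2+|\Psi|^2$. Apart from the contribution of the errors, it satisfies
$$\partial_s\mathfrak e=-\mathfrak e+2\operatorname{div}(\Pi\cdot\Xi)+2\sigma_1^2\,\phi\cdot\Pi .$$
The last term is at most $2\sigma_1\mathfrak e$. After integration by parts against $w$, the divergence term contributes at most $(1-\sigma)\int w\mathfrak e$. Thus $\mathcal E_0=\int w\mathfrak e$ obeys
$$\partial_s\mathcal E_0\le-\tfrac78\sigma\mathcal E_0+C\vartheta^{1/2}\mathcal N^2 .$$

**Step 3: higher derivatives.** For $1\le j\le3$ let
$$\mathcal E_j=\int w\big(|D^j\Pi|^2+|D^j\Psi|^2\big),$$
and apply $D^j$ to the last two equations of (4.5). The damping contributes $-\mathcal E_j$, and the weight contributes at most $(1-\sigma)\mathcal E_j$.

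The curvature commutators involve at most $j-1$ derivatives of $(\Pi,\Psi)$. So does $D^j\phi=D^{j-1}(P^{-1}\Psi)$. The terms containing $P-I$ or $\mathcal R$ are handled by integration by parts and (2.1). Hence
$$\partial_s\mathcal E_j\le-\sigma\mathcal E_j+C\mathcal E_j^{1/2}(\mathcal E_0+\dots+\mathcal E_{j-1})^{1/2}+C\vartheta^{1/2}\mathcal N^2 .$$
Let $\mathcal E=\sum_{j=0}^3\sigma_2^j\mathcal E_j$, which is comparable to $\mathcal N^2$. Choosing first $\sigma_2>0$ small and then $\vartheta$ small, we obtain
$$\partial_s\mathcal E\le-\tfrac12\sigma\mathcal E .$$

**Step 4: conclusion.** We have
$$w\,e^{-2\sigma d(o,\cdot)}\lesssim e^{-(1+\sigma)d(y,\cdot)}+e^{-(1+\sigma)d(o,\cdot)}.$$
So (4.1) and (4.2) give $\mathcal E(0)\lesssim\vartheta^2$, uniformly in $y$. Since $w\approx1$ on the unit ball about $y$, and $y$ is arbitrary,
$$\|(\phi,\Psi_0,\Psi)\|_{H^3_{ul}}\lesssim\vartheta e^{-\sigma s/4}.$$

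Now (4.3) gives $\|B\|_{H^3_{ul}}\lesssim\vartheta e^{-\sigma s/4}$. It also shows that $P-I$ and $\varpi$ are $O(\vartheta)$ and converge in $H^3_{ul}$. This closes the bootstrap and proves that $\gamma_\tau$ converges. By the Gauss equation, the curvature of $\gamma_\tau$ is $-\det(I+B)+Q$, which tends to $-1$.

Finally, the slices have positive second fundamental form. Along a future trajectory, (2.3) therefore gives $\ddot\tau\le C(1+\dot\tau)$. So $\tau$ is bounded on bounded parameter intervals. ∎

## 5. Cylindrical waves have almost hyperbolic slices

We use the following decay theorem of Christodoulou and Tahvildar-Zadeh [CT2], in the form quoted in [Kr, §2]. *A radial wave map from $\mathbb R^{1+2}$ to the hyperbolic plane with smooth compactly supported data satisfies, for $t\ge0$,*
$$|\partial_v\bar\phi|_h\lesssim v^{-3/2},\qquad |\partial_u\bar\phi|_h\lesssim v^{-1/2}(1+|u|)^{-1}. \tag{5.1}$$

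In $u>0$, write $u=e^{s-\rho}$ and $v=e^{s+\rho}$. The Minkowski metric becomes
$$e^{2s}(-ds^2+d\rho^2+\sinh^2\!\rho\,d\theta^2),$$
so $(\rho,\theta)$ are polar coordinates on $\mathbb H^2$. Throughout this section, $s$ is large.

**Lemma 6.** *The map $\bar\phi$ is $O(v^{-1/8})$, and so are all its mixed derivatives with respect to $\partial_s$ and the connection of $\mathbb H^2$.*

*Proof.* We have $\partial_s=u\partial_u+v\partial_v$ and $\partial_\rho=v\partial_v-u\partial_u$. Integrating (5.1) from $u=2$ shows that $\bar\phi\to0$ uniformly as $s\to\infty$. Writing $\partial=(\partial_s,D)$, we also get
$$|\partial\bar\phi|\lesssim v^{-1/2}\le e^{-s/2}.$$

The map has compact support on each slice $s=\text{const}$. It solves an equation of the form
$$(\partial_s^2+\partial_s-\Delta_{\mathbb H^2})\bar\phi=\Gamma(\bar\phi)(\partial\bar\phi,\partial\bar\phi).$$
Since $-\Delta_{\mathbb H^2}\ge\frac14$, the spectral theorem shows that the linear propagator on $H^{j+1}\times H^j$ has norm $\lesssim(1+s)e^{-s/2}\lesssim e^{-s/4}$.

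Let $N_j(s)$ be the $H^{j+1}\times H^j$ norm of $(\bar\phi,\partial_s\bar\phi)$. By Moser's inequality, the right side of the equation has $H^j$ norm $\lesssim e^{-s/2}N_j$. Duhamel's formula gives
$$e^{s/4}N_j(s)\le C_j+C_j\int_{s_0}^se^{-s'/2}\,e^{s'/4}N_j(s')\,ds' .$$
By Gronwall's inequality, $N_j\lesssim e^{-s/4}$ for every $j$. On the support we have $u\ge2$, and hence $e^{-s/4}\le v^{-1/8}$. Sobolev embedding and the equation complete the proof. ∎

In the rest of this section, $O(\cdot)$ includes the same bound for all derivatives by $u\partial_u$ and $v\partial_v$. By (1.3) and Lemma 6,
$$v\partial_vk=(r/v)\,|v\partial_v\bar\phi|_h^2=O(v^{-1/4}).$$
Integrating from $v=\infty$ gives
$$k(u,v)=k_\infty(u)+O(v^{-1/4}), \tag{5.2}$$
where $k_\infty$ is smooth and vanishes for $u\le2$. Setting $v=u$ shows that $k_\infty=\log\alpha+O(u^{-1/4})$ for large $u$.

We absorb the nondecaying function $k_\infty$ into a new retarded time,
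$$\hat u=\alpha^{-2}\int_0^ue^{2k_\infty(u')}\,du' .$$
Then $\hat u=\alpha^{-2}u$ for $u\le2$, and $\hat u=u(1+O(u^{-1/4}))$ for large $u$. In particular,
$$(\hat u-u)/v=O(v^{-1/4}). \tag{5.3}$$
Replacing $u\partial_u$ by $\hat u\partial_{\hat u}$ does not change the meaning of $O(\cdot)$.

Choose a smooth cutoff $\chi(\rho)\in[0,1]$ that equals $0$ for $\rho\le1$ and $1$ for $\rho\ge2$. Define
$$f=\alpha^2v\big(\chi\hat u+(1-\chi)u\big),\qquad H=\{u>0,\ f=\tau_0^2\}.$$
Since $f\approx e^{2s}$ and $\partial_sf>0$, the surface $H$ is a graph over $\mathbb H^2$. For large $\tau_0$ it lies in $t>0$, and $f=uv$ near $H\cap\{u<2\}$.

**Lemma 7.** *Given $\vartheta>0$, the data induced by $(\bar g,\bar\phi)$ on $H$ are $(\frac1{16},\vartheta)$-hyperbolic at scale $\tau_0$ for all large $\tau_0$.*

*Proof.* Let $o$ be the point of $H$ on the axis.

First consider $\rho\le3$. There $k-\log\alpha=O(e^{-s/4})$, and this function is even in $\rho$ and vanishes at $\rho=0$. Use $s'=s-\log(\tau_0/\alpha)$ as the time coordinate. As $\tau_0\to\infty$, the metric $\tau_0^{-2}\bar g$ converges smoothly near $H$, including at the axis, to the Minkowski metric. Also $f/\tau_0^2\to e^{2s'}$ and $\bar\phi\to0$ smoothly. So (4.1) holds on this part for large $\tau_0$.

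For $\rho\ge2$, write $\hat u=e^{\hat s-\hat\rho}$ and $v=e^{\hat s+\hat\rho}$. By (5.3), $\hat\rho\ge1$ near $H$ when $\tau_0$ is large. We have $f=\alpha^2e^{2\hat s}$, and (5.2) and (5.3) give
$$\bar g=\alpha^2e^{2\hat s}\Big[\big(1+O(v^{-1/4})\big)(-d\hat s^2+d\hat\rho^2)+\big(1+O(v^{-1/4})\big)\sinh^2\!\hat\rho\,d\theta^2\Big].$$
Hence $\gamma$ is complete, $d(o,\cdot)\le2\hat\rho+C$, and $|D^jB_0|\lesssim v^{-1/4}$. On $H$ we have $v=\alpha^{-1}\tau_0e^{\hat\rho}$. So Lemma 6 gives
$$|D^jU_0|\lesssim v^{-1/8}\lesssim\tau_0^{-1/8}e^{-d(o,\cdot)/16}.$$
The constants do not depend on $\tau_0$, and the lemma follows. ∎

## 6. Proof of Theorem 1

We choose the constants in the following order.

1. Take $c$ from Proposition 4, and set $\sigma=c/4\le\frac1{16}$.
2. Take $\vartheta$ from Proposition 5.
3. By Lemma 7, fix $\tau_0$ so that the background data on $H$ are $(\sigma,\vartheta/2)$-hyperbolic.
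4. Let $\mathcal P=\{t\ge0\}\setminus\{u>0,\ f>\tau_0^2\}$ be the coordinate region between $\Sigma$ and $H$. The set $\mathcal P\cap\{u\ge\frac14\}$ is compact. Fix $T$ so that this set lies in $t<T-1$.

The size $\varepsilon$ is chosen last.

### Step 1: the solution between $\Sigma$ and $H$

Regard the solution of Proposition 4 as defined on $\{t\ge0,\ u\le2\}$, by setting $r=\lambda$ and $t=\lambda-r_0$.

Carry out the null geodesic construction of §3 inside the solution of Lemma 3. This gives a map $\iota$ from $\{0\le t\le T-1,\ u\le2\}$ into the slab. It is the identity at $t=0$, and it tends uniformly to the identity in $C^6$ as $\varepsilon\to0$. The pullback of the slab solution by $\iota$ satisfies (3.3)–(3.4). By uniqueness, it equals the exterior solution.

Choose a cutoff $\chi_1$, compactly supported in $\{\frac14<u<2,\ 0\le t<T-1\}$, that equals $1$ near $\mathcal P\cap\{\frac12\le u\le\frac32\}$. For small $\varepsilon$, the map $\mathrm{id}+\chi_1(\iota-\mathrm{id})$ is a diffeomorphism of the slab. Pull the slab solution back by it. The result agrees with the exterior solution near $\mathcal P\cap\{\frac12\le u\le\frac32\}$.

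Use this pullback in $u\ge\frac12$, and the exterior solution in $u\le\frac32$. We obtain a smooth solution $(g,\phi)$ on a neighborhood of $\mathcal P$ in $\{t\ge0\}$. As $\varepsilon\to0$, it converges to the background in $C^5$ on compact sets.

### Step 2: the perturbed data on $H$ are $(\sigma,\vartheta)$-hyperbolic

We first treat the end of $H$, uniformly for small $\varepsilon$. Constants may now depend on $\tau_0$. Near the end,
$$0<u=R+2-r_0\le1,\qquad f=u(2\lambda+u)\approx\tau_0^2 .$$
Put $\varsigma=(u/r_0)^{1/2}$, so that $\varsigma\lesssim\lambda^{-1/2}$. Introduce the frame
$$F_1=\lambda L=E_1,\qquad F_2=uN=\varsigma^2E_2,\qquad F_3=\sqrt{u\lambda}\,e=\varsigma E_3 .$$
Its nonzero inner products are $-g(F_1,F_2)=g(F_3,F_3)=u\lambda$. Also $F_1u=F_3u=0$ and $F_2u=u$. All $F$-derivatives of $\varsigma$ are $O(\varsigma)$, so the bounds (3.5) also hold for $F$-derivatives.

The formulas (3.2) hold for the frame $F_i$, with two changes:

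- $x_2=-1$ is replaced by $F_2\log u=1$;
- for $i=2,3$, each of $a_i,\beta_i,\nu_i$, and also $\mu_2$, is multiplied by a positive integer power of $\varsigma$.

The coefficient $\mu_3$ is unchanged. Write $\simeq$ for equality up to errors that are $O(\lambda^{-c})$, together with five $F$-derivatives. By (3.5),
$$\nabla_{F_1}F_1\simeq F_1,\qquad \nabla_{F_2}F_2\simeq F_2,\qquad \nabla_{F_3}F_1\simeq F_3,\qquad \nabla_{F_3}F_3\simeq F_2,$$
$$\nabla_{F_1}F_3\simeq\nabla_{F_2}F_3\simeq\tfrac12F_3,$$
and the other three covariant derivatives are $\simeq0$. Furthermore,
$$F_1\log f\simeq F_2\log f\simeq1,\qquad F_3\log f\simeq0,\qquad 2u\lambda/f\simeq1 .$$

It follows that $\tau_0n\simeq F_1+F_2$ on $H$, and that $\gamma$ has an orthonormal frame $\simeq(F_1-F_2,\ \sqrt2F_3)$. The formulas above give
$$\nabla_{F_1-F_2}(F_1+F_2)\simeq F_1-F_2,\qquad \nabla_{F_3}(F_1+F_2)\simeq F_3 .$$
Thus the leading part of $\tau_0S$ is the identity. Using (3.5) for $V$ as well, we conclude that
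$$|D^jB_0|+|D^jU_0|\lesssim\lambda^{-c}\quad(j\le4),\qquad |D\log\lambda|=1+O(\lambda^{-c}).$$

The function $\log\lambda$ is proper on the end and has bounded gradient, so $\gamma$ is complete. Following its gradient flow inward gives $d(o,\cdot)\le2\log\lambda+C$. Since $\sigma=c/4$,
$$|D^jB_0|+e^{\sigma d(o,\cdot)}|D^jU_0|\lesssim\lambda^{-c/2}\qquad(j\le4).$$
So (4.1) holds outside a compact subset of $H$ that does not depend on $\varepsilon$. On that compact set, it holds for small $\varepsilon$ by Step 1 and the choice of $\tau_0$.

### Step 3: gluing and completeness

Attach the development given by Proposition 5 to $\mathcal P$ along $H$. The solution of Step 1 extends slightly beyond $H$, and in Gaussian coordinates it solves (4.3)–(4.4). By local uniqueness, the glued solution is smooth. The map $\phi$ is bounded on it.

*The surface $\Sigma$ is a Cauchy surface.* A past-inextendible causal curve starting above $H$ reaches $H$, since the $\gamma_\tau$ are uniformly equivalent to a complete metric. It then stays in $\mathcal P$. It cannot remain forever in the compact set $\mathcal P\cap\{u\ge1\}$, on which $dt$ is timelike. So it either reaches $\Sigma$ or enters $\{u<1\}$. In the latter case, (3.6) shows that it stays there and reaches $\Sigma$.

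*Trajectories are future complete.* Let $\xi$ be a trajectory with no future endpoint. If it meets $\mathcal P\cap\{u\ge1\}$, then by (3.6) it cannot leave this compact set through $u=1$, so it crosses $H$. There are therefore two cases.

- It eventually lies above $H$. Then $\tau\to\infty$ along it, and its parameter is unbounded by Proposition 5.
- It stays in $\mathcal P\cap\{u<1\}$. Then $\eta\to\infty$ by (3.6), and its parameter is unbounded by Proposition 4.

The time reverse of a cylindrical wave is a cylindrical wave, so the same construction applies to the past. The two halves join smoothly by local uniqueness. The resulting globally hyperbolic development is causally geodesically complete. It is therefore inextendible, and so it is the maximal development.

It remains to consider $\mathbf g$. The potential $\mathcal A$ exists globally, because the development is diffeomorphic to $\mathbb R^3$. A causal curve of $\mathbf g$ projects to a causal curve $\xi$ of $g$, and
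$$|\dot z+\mathcal A(\dot\xi)|\le e^{-2\phi^1}|g(\dot\xi,\dot\xi)|^{1/2}.$$
So if $\xi$ has an endpoint, the original curve has one too. Hence $\Sigma\times\mathbb R$ is a Cauchy surface for $\mathbf g$, and inextendible causal geodesics of $\mathbf g$ project to trajectories without endpoints. These trajectories are complete, and the two parameters are comparable because $\phi$ is bounded. This proves (a).

For (b), take the regions $\mathcal P\cap\{u\ge1\}$, $\mathcal P\cap\{u\le1\}$ and $[\tau_0,\infty)\times H$. The assertions follow from Step 1 and Propositions 4 and 5, since $\operatorname{Riem}(g)=\Omega$ is quadratic in $d\phi$. ∎
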